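\documentclass[12pt]{article}
\usepackage[letterpaper,margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\spn}{span}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{\Large\bf The Critical Smoothness for the Recurrence of\\ Integrals of Quasi-Periodic Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\vspace{-1cm}

\begin{abstract}
Poincar\'e observed that the integral of a continuous quasi-periodic function with mean zero can tend to infinity. Kozlov conjectured, and Moshchevitin proved, that sufficient smoothness rules this out. We determine how much smoothness is needed. For $d+1$ frequencies, the critical H\"older exponent is the maximum of $(2-\gamma)(1+\gamma+\dots+\gamma^{d-1})$ over $1\le\gamma\le2$. It equals $d$ precisely when $d\le3$, and it is asymptotic to $2^{d+1}/(ed)$. The same number is critical for the existence of Besicovitch cylindrical transformations over rotations of the $d$-dimensional torus. The proof combines lattice point counting in Bohr sets with a new inequality for greedy bases.
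\end{abstract}

\section{Introduction}

Integrals along linear flows on tori are among the oldest objects in the theory of small divisors. They describe, for example, the first-order drift of the action variables in a perturbed integrable system. If the integrand has mean zero, the integral grows sublinearly, and for almost every initial point it keeps returning close to zero \cite{Atkinson}. Whether it does so for \emph{every} initial point depends on the regularity of the integrand.

Poincar\'e \cite{Poincare} showed that continuity is not enough. His example rests on a lacunary series of the form
\begin{equation}\label{eq:poincare}
\int_0^t\sum_{j}b_j\sin(2\pi\vartheta_js)\,ds=\sum_j\frac{b_j}{\pi\vartheta_j}\sin^2(\pi\vartheta_jt),
\end{equation}
in which the numbers $\vartheta_j\downarrow0$ are integer combinations of two basic frequencies. Before one term on the right has returned to zero, the next one has become large. Kozlov \cite{Kozlov76,Kozlov78} proved that this cannot happen for smooth functions of two frequencies, and he conjectured the same for any number of frequencies. For two frequencies, one continuous derivative suffices, by the Denjoy--Koksma inequality; see \cite{Herman,Sidorov}. For three or more frequencies, that inequality fails even for analytic functions \cite{Yoccoz}. Kozlov's conjecture was nevertheless confirmed, by Konyagin \cite{Konyagin} for odd functions and by Moshchevitin first for three frequencies \cite{Mos95} and then in general \cite{Mos98}. The number of derivatives required in \cite{Mos98} grows faster than exponentially with the dimension. In the other direction, non-recurrent examples of finite smoothness can be found in \cite{FL,Mos10,Mos23}. To our knowledge, the optimal smoothness has not been known for any number of frequencies greater than two.

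In this paper, we find it in all dimensions. On the torus $\T^{d+1}=\R^{d+1}/\Z^{d+1}$, the critical exponent is
\begin{equation}\label{eq:rd}
r_d:=\max_{1\le\gamma\le2}P_d(\gamma),\qquad\text{where}\quad P_d(\gamma):=(2-\gamma)(1+\gamma+\dots+\gamma^{d-1}).
\end{equation}
Two regimes occur. For $d\le3$, the maximum is attained at $\gamma=1$ and equals $d$, the value suggested by the loss of derivatives in the cohomological equation for typical frequencies. For $d\ge4$, the maximum moves into the interior of the interval, and $r_d$ is strictly larger than $d$ and grows exponentially.

Our main contribution is the proof of recurrence above $r_d$. No Diophantine condition is imposed, so many resonances can be active at once, in any order and with arbitrary linear relations among them. We deal with them in two steps. First, we construct a nested family of Bohr sets on which the integral is almost additive. If the integral stayed above a positive constant, it would have to grow at a linear rate governed by the density of these sets. Second, we bound that density from below. The geometry of numbers turns this task into a system of linear inequalities indexed by bases of resonances, and the number $r_d$ emerges when we look for a bounded system of multipliers for these inequalities.

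Section~\ref{sec:main} contains the recurrence theorem, the matching examples, a consequence for cylindrical transformations, and some open questions. Section~\ref{sec:prelim} collects the tools, chief among them the inequality for greedy bases in Theorem~\ref{thm:greedy}. The main results are proved in Section~\ref{sec:proofs}.

\section{Main results}\label{sec:main}

Let $d\ge1$ and $n:=d+1$. A vector $\omega\in\R^n$ is \emph{non-resonant} if $k\cdot\omega\ne0$ for all $k\in\Z^n\setminus\{0\}$. For $r>0$, the class $C^r$ consists of the functions that have continuous derivatives up to order $\lfloor r\rfloor$, the highest of which are H\"older continuous with exponent $r-\lfloor r\rfloor$ if $r$ is not an integer.

\begin{definition}
Let $\omega\in\R^n$ be non-resonant, and let $f:\T^n\to\R$ be continuous with mean zero. The integral
\[
I(t,x):=\int_0^tf(x+s\omega)\,ds,\qquad t\in\R,
\]
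is called \emph{recurrent} at $x\in\T^n$ if $\liminf_{t\to\infty}|I(t,x)|=0$.
\end{definition}

\begin{theorem}\label{thm:rec}
Let $r>r_d$. For every non-resonant $\omega\in\R^{d+1}$ and every $f\in C^r(\T^{d+1})$ with mean zero, the integral $I$ is recurrent at every point.
\end{theorem}

The next result shows that $r_d$ cannot be lowered.

\begin{theorem}\label{thm:ex}
Suppose that $0<r<r_d$, or that $d\ge4$ and $r=r_d$. Then there exist a non-resonant $\omega=(1,\alpha)\in\R^{d+1}$ and $f\in C^r(\T^{d+1})$ with mean zero such that $I(t,0)\to+\infty$ as $|t|\to\infty$.
\end{theorem}

Thus, for $d\ge4$, recurrence holds throughout the class $C^r$ if and only if $r>r_d$. We claim no novelty for the method behind Theorem~\ref{thm:ex}. The function is a series of Poincar\'e's type, whose smoothness was related to the ordinary and uniform Diophantine exponents of the frequencies by Moshchevitin \cite{Mos23}. The frequency vector has the regular pattern of approximations that is familiar from \cite{MM,Roy}. We give a direct construction in order to reach the exact exponent, including the endpoint.

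\begin{remark}\label{rem:values}
We have $P_1(\gamma)=2-\gamma$, $P_2(\gamma)=2-\gamma(\gamma-1)$, and $P_3(\gamma)=3-(\gamma-1)^2(\gamma+1)$. Hence $r_d=d$ for $d\le3$. In general, $P_d(1)=d$ and $P_d'(1)=d(d-3)/2$, so $r_d>d$ for $d\ge4$. Numerically,
\[
r_4\approx4.33,\qquad r_5\approx6.61,\qquad r_6\approx10.54.
\]
The substitution $\gamma=2-u/d$ gives $r_d\sim2^{d+1}/(ed)$ as $d\to\infty$.
\end{remark}

The two factors of $P_d$ have the following informal meaning. Suppose that $\vartheta_j=k_j\cdot\omega$ in \eqref{eq:poincare}, where $\log|k_j|\approx\gamma^j$ and any $d+1$ consecutive vectors $k_j$ are independent. Their determinant is a nonzero integer, which limits $-\log\vartheta_{j-1}$ to about $\gamma^j+\dots+\gamma^{j+d-1}$. When the term with index $j-1$ returns to zero, the term with index $j$ is still growing quadratically and has size about $|k_j|^{-r}\vartheta_j/\vartheta_{j-1}^2$. This accounts for the factor $2-\gamma$. Theorem~\ref{thm:rec} says that no other arrangement of resonances, amplitudes, and phases does better.

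We now turn to discrete time. Let $(1,\alpha)\in\R^{d+1}$ be non-resonant, and let $\varphi:\T^d\to\R$ be continuous with mean zero. The \emph{cylindrical transformation}
\[
(y,u)\longmapsto(y+\alpha,u+\varphi(y)),\qquad(y,u)\in\T^d\times\R,
\]
has iterates of the form $(y+N\alpha,u+S_N(y))$, $N\in\Z$, where $S_N(y)=\sum_{m=0}^{N-1}\varphi(y+m\alpha)$ for $N\ge0$. It is called \emph{Besicovitch} if it is topologically transitive and has a discrete orbit, that is, $|S_N(y)|\to\infty$ as $|N|\to\infty$ for some $y$. The first example is due to Besicovitch \cite{Besicovitch}, and the size of the set of discrete orbits is studied in \cite{Dymek,FL}.

\begin{corollary}\label{cor:cyl}
Let $d\ge1$.
\begin{enumerate}[(i)]
\item If $r>r_d$ and $\varphi\in C^r(\T^d)$, then $\liminf_{N\to\infty}S_N(y)\le0\le\limsup_{N\to\infty}S_N(y)$ for every $y\in\T^d$. In particular, there is no discrete orbit.
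\item If $r$ is as in Theorem~\ref{thm:ex}, then there is a Besicovitch transformation of class $C^r$ over some minimal rotation of $\T^d$.
\end{enumerate}
\end{corollary}

Fr\k{a}czek and Lema\'nczyk \cite[Appendix A]{FL} asked whether Besicovitch transformations can be $C^1$ over $\T^2$, or $C^\infty$ over tori of higher dimension. A negative answer to the second question can already be deduced from \cite{Mos98}. Corollary~\ref{cor:cyl} gives the critical regularity in each dimension.

\paragraph{Notations.} The letter $L$ stands for a large constant whose value can change from line to line. It may depend on $d,r,f$, and the parameter $\delta$ below, but never on the frequency cutoff $K$. We write $|k|$ for the Euclidean norm of a vector, $|D|$ for the volume of a set, and $\|y\|$ for the distance from $y\in\R^d$ to $\Z^d$ in the maximum norm. Elements of $\Z^n$ are written as $k=(k^0,\bar k)\in\Z\times\Z^d$.

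\paragraph{Outlook and some open questions.}
\begin{enumerate}[1.]
\item Theorems~\ref{thm:rec} and~\ref{thm:ex}, together with the classical case $d=r=1$, leave exactly two pairs $(d,r)$ undecided, namely $(2,2)$ and $(3,3)$. We expect recurrence in both cases.
\item For a fixed vector $\omega$, one can ask for the critical smoothness in terms of its Diophantine properties. Is it determined by the successive minima functions of parametric geometry of numbers \cite{Roy}?
\item For $d\ge2$ and $r<r_d$, how large can the Hausdorff dimension of the set of non-recurrent points of a $C^r$ function be?
\end{enumerate}

\section{Some preliminary estimates}\label{sec:prelim}

In this section and in Section~\ref{sec:recproof}, we fix a non-resonant vector $\omega=(1,\alpha)$ and put $\theta(k):=k\cdot\omega$. We need three kinds of tools: lower bounds for the number of lattice points in a convex body, a way of combining many such bounds, and an estimate showing that the integral is almost additive on suitable times.

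\subsection{Background on lattice points}

Near-returns of the rotation by $\alpha$ are described by the lattice
\[
\Gamma:=\{(t,t\alpha-p):t\in\Z,\ p\in\Z^d\}\subset\R\times\R^d,
\]
which has covolume one. For $k\in\Z^n$, consider the linear form $\ell_k(t,\xi):=t\theta(k)-\bar k\cdot\xi$. In the coordinates $(t,p)$, the lattice $\Gamma$ becomes $\Z^n$ and $\ell_k$ becomes the scalar product with $k$.

We use van der Corput's form of Minkowski's theorem \cite[Chapter III]{Cassels}: a symmetric convex body of volume $v$ in an $m$-dimensional space contains at least $2^{-m}v/H$ points of any lattice of covolume $H$, the origin included. The following consequences are standard.

\begin{lemma}\label{lem:count}
Let $\cE\subset\R^n$ be a symmetric convex body.
\begin{enumerate}[(i)]
\item We have $\#(2\cE\cap\Gamma)\le4^n\,\#(\cE\cap\Gamma)$.
\item If $0\le m\le d$, the vectors $k_1,\dots,k_m\in\Z^n$ are linearly independent, and $|\ell_{k_i}|\le w_i$ on $\cE$, then
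\[
\#(\cE\cap\Gamma)\ge\frac{2^{-n}|\cE|}{w_1\cdots w_m}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
If $q,q'\in2\cE\cap\Gamma$ are congruent modulo $4\Gamma$, then $(q-q')/4\in\cE\cap\Gamma$. This gives (i).

For (ii), we work in the coordinates $(t,p)$. Let $W$ be the orthogonal complement of $k_1,\dots,k_m$, and let $H:=|k_1\wedge\dots\wedge k_m|$. The lattices $W\cap\Z^n$ and $W^\perp\cap\Z^n$ have the same covolume \cite{Schmidt}, which is at most $H$. The projection of $\cE$ onto $W^\perp$ has volume at most $2^mw_1\cdots w_m/H$. By the Brunn--Minkowski inequality, the central section is the largest of the sections of $\cE$ parallel to $W$. Thus $\cE\cap W$ has $(n-m)$-dimensional volume at least $2^{-m}|\cE|H/(w_1\cdots w_m)$. Now apply van der Corput's theorem in $W$.
\end{proof}

Small divisors can be arbitrarily small, but those of bounded order occupy only a few scales.

\begin{lemma}\label{lem:clusters}
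For $K\ge1$, the set $\{|\theta(k)|:k\in\Z^n,\ 0<|k|\le K\}$ is covered by $n$ intervals of the form $[u,nK^nu]$ with $u>0$.
\end{lemma}

\begin{proof}
Among the integer vectors of norm at most $K$, choose $k_1,\dots,k_n$ successively so that $k_m$ minimizes $|\theta|$ outside $\spn(k_1,\dots,k_{m-1})$. Given $k$ with $0<|k|\le K$, let $m$ be minimal with $k\in\spn(k_1,\dots,k_m)$. Then $|\theta(k)|\ge|\theta(k_m)|$. By Cramer's rule, applied to a nonzero $m\times m$ minor, and Hadamard's inequality, the coefficients of $k$ with respect to $k_1,\dots,k_m$ have modulus at most $K^m$. Hence $|\theta(k)|\le nK^n|\theta(k_m)|$.
\end{proof}

\subsection{An inequality for greedy bases}\label{sec:greedy}

Let $(\cC,<)$ be a finite totally ordered set. Each $c\in\cC$ carries a vector $v_c\in\R^d$ and two numbers, $\lambda_c\in\R$ and $h_c\ge0$. Let $\cC_0$ be the set of the $d$ smallest elements, and assume that their vectors form a basis of $\R^d$.

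Independently of the order $<$, we list the elements of $\cC$ by decreasing $\lambda_c$, breaking ties once and for all. For $\cC_0\subseteq\cA\subseteq\cC$, the \emph{greedy basis} $G(\cA)$ consists of those $c\in\cA$ whose vector is not in the span of the vectors of the elements of $\cA$ listed before $c$. It has $d$ elements and the following two properties.
\begin{enumerate}
\item[(G1)] It maximizes $\sum\lambda_c$ among all subsets of $\cA$ whose vectors form a basis of $\R^d$.
\item[(G2)] If $\cC_0\subseteq\cA'\subseteq\cA$, then $G(\cA)\cap\cA'\subseteq G(\cA')$.
\end{enumerate}
Property (G1) is the optimality of the greedy algorithm \cite[Section 1.8]{Oxley}, and (G2) is immediate from the definition. Greedy bases control the volume of an intersection of slabs.

\begin{lemma}\label{lem:volume}
Let $\eps_c>0$ satisfy $|v_c|/\eps_c\le e^{\lambda_c}$, and let
$D(\cA):=\{\xi\in\R^d:|v_c\cdot\xi|\le\eps_c\text{ for all }c\in\cA\}$.
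Then
\[
|D(\cA)|\ge(2/d)^d\exp\Big(-\sum_{c\in G(\cA)}\lambda_c\Big).
\]
\end{lemma}

\begin{proof}
Among the vectors $v_c/\eps_c$, $c\in\cA$, choose $u_1,\dots,u_d$ with maximal $|\det(u_1,\dots,u_d)|$. By Cramer's rule, each $v_c/\eps_c$ is a combination of the $u_i$ with coefficients in $[-1,1]$. So $D(\cA)$ contains the parallelepiped $\{\xi:\max_i|u_i\cdot\xi|\le1/d\}$, which has volume $(2/d)^d/|\det(u_1,\dots,u_d)|$. The claim follows from Hadamard's inequality and (G1).
\end{proof}

The next theorem is the only step in the proof of recurrence that uses the value of $r_d$.

\begin{theorem}\label{thm:greedy}
Let $d\ge2$, $r>r_d$, and $E\ge0$. Suppose that $\lambda_c\le E$ for $c\in\cC_0$. Suppose also that
\begin{equation}\label{eq:system}
\lambda_c+(r-1)h_c\le E+\sum_{e\in G(\cA),\ e<c}\lambda_e+\sum_{e\in G(\cA),\ e\ge c}h_e
\end{equation}
whenever $c\in G(\cA)\setminus\cC_0$ and $\cA$ contains every element of $\cC$ smaller than $c$. Then
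\[
\sum_{c\in G(\cC)}\lambda_c\le L_0E,
\]
where $L_0$ depends only on $d$ and $r$.
\end{theorem}

\begin{proof}
We shall add up instances of \eqref{eq:system} with nonnegative multipliers. These are produced by a procedure in which a clock runs forward from time $2$, while elements are marked and deleted from a set $\cA$. Initially $\cA=\cC$ and nothing is marked.

By (G2), an element of $G(\cA)$ remains in the greedy basis until it is deleted. Deleting an element outside $G(\cA)$ does not change the basis, and deleting an element of $G(\cA)$ lets exactly one new element enter. We call the unmarked elements of $G(\cA)$ \emph{waiting}. The \emph{entry time} of a waiting element is the time at which it entered the basis. For the elements of $G(\cC)$, we define the entry time to be $1$.

The procedure consists of rounds. Suppose that a round begins at time $M$, where $M=2$ for the first round. If there is no waiting element outside $\cC_0$, we stop and put $M_*:=M$. Otherwise we do the following.
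\begin{enumerate}[(a)]
\item Let $c$ be the largest waiting element with respect to $<$, let $s$ be its entry time, and put $\mu_c:=M-s\ge0$. Mark $c$, and delete all unmarked elements larger than $c$. None of these lies in $G(\cA)$.
\item Schedule $c$ for deletion at time $M+(r-1)\mu_c$.
\item Let the clock run until $M':=M+\mu_c$, carrying out one by one all deletions that fall due in $[M,M']$. The next round begins at time $M'$.
\end{enumerate}
Each round marks a new element, so the procedure stops. Elements of $\cC_0$ are never marked or deleted. Marked elements stay in the basis until their deletion, so every entering element is unmarked. By (a), elements are marked in decreasing order.

\emph{Step 1: adding the inequalities.} Consider a time in the interval $(M,M')$ of the round in which $c$ is marked. Since $r>r_d\ge2$, the element $c$ has not yet been deleted. No element smaller than $c$ has been marked or deleted, and all elements $e\ge c$ of $\cA$ are marked. Thus \eqref{eq:system} applies and gives
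\begin{equation}\label{eq:instant}
\lambda_c+(r-1)h_c\le(d+1)E+\sum_{e\notin\cC_0\text{ waiting}}\lambda_e+\sum_{e\in\cA\text{ marked}}h_e.
\end{equation}
We integrate \eqref{eq:instant} over the time interval $(2,M_*)$. The left-hand side yields $\sum_c\mu_c(\lambda_c+(r-1)h_c)$, summed over all elements that are ever marked. Every element $c\notin\cC_0$ that is ever waiting is among them. Within $(2,M_*)$, it waits for a time exactly $\mu_c-1$ if $c\in G(\cC)$, and exactly $\mu_c$ otherwise. It is then a marked element of $\cA$ for a time at most $(r-1)\mu_c$. As $h_c\ge0$, cancellation leaves
\[
\sum_{c\in G(\cC)\setminus\cC_0}\lambda_c\le(d+1)E\,(M_*-2).
\]
The elements of $\cC_0$ contribute at most $dE$. It therefore suffices to bound $M_*$ in terms of $d$ and $r$.

\emph{Step 2: bounding the running time.} Attach a number to each of the $d$ elements of $G(\cA)$: its entry time if it is waiting, and its scheduled deletion time if it is marked. Let $\Pi$ be the product of these numbers. Initially $\Pi=1$. A scheduled deletion does not change $\Pi$, because the entering element receives the number of the deleted one. So the only change during a round is that the factor $s$ is replaced by $s':=M+(r-1)(M-s)$.

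Put $\gamma:=M'/M=2-s/M\in[1,2)$. By \eqref{eq:rd}, we have $(2-\gamma)(\gamma^d-1)\le r_d(\gamma-1)$, and hence
\[
\frac{s'}{s}=1+r\,\frac{\gamma-1}{2-\gamma}\ge1+\frac r{r_d}(\gamma^d-1).
\]
Choose $\beta>0$ with $2^\beta(d+\beta)/d\le r/r_d$. Comparing derivatives on $[1,2]$ shows that the right-hand side is at least $\gamma^{d+\beta}$. Multiplying over all rounds, we find that the final value of $\Pi$ is at least $(M_*/2)^{d+\beta}$. On the other hand, each of its $d$ factors is at most $rM_*$. Therefore $M_*^\beta\le2^{d+\beta}r^d$.
\end{proof}

\subsection{Frequency block estimates}\label{sec:blocks}

Let $f\in C^r(\T^n)$ have mean zero, write $I(t):=I(t,0)$, and let $K$ be a large power of two. We decompose $f$ according to both the size of $k$ and the size of $\theta(k)$. A \emph{block} is a pair $B=(U,V)$, with $U\in\{2,4,\dots,K\}$ and $V\in2^{\Z}$, for which the set
\[
\{k\in\Z^n:\ U/4\le|k|\le U,\ \ V/4\le|\theta(k)|\le V\}
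\]
is nonempty. We write $k\in B$ for membership in this set. The \emph{curvature} of $B$ is $\kappa_B:=U^{-r}V$, so that
\begin{equation}\label{eq:curv}
\kappa_B\le4|k|^{-r}|\theta(k)|\qquad\text{for }k\in B.
\end{equation}
By Lemma~\ref{lem:clusters}, there are at most $L\log^2K$ blocks, and the numbers $\log\kappa_B$ are covered by $n$ intervals of length $L\log K$.

\begin{lemma}\label{lem:blocks}
There are real trigonometric polynomials $F_B$ on $\T^n$ such that
\begin{equation}\label{eq:decomp}
I(t)=\sum_B\big(F_B(t\omega)-F_B(0)\big)+R(t),
\end{equation}
where $R(0)=0$ and $R$ is Lipschitz with a constant $\eta\le LK^{-r}$. Moreover, if $z,z'\in\R^n$ satisfy $|k\cdot z|\le\tau|\theta(k)|$ and $|k\cdot z'|\le\tau'|\theta(k)|$ for all $k\in B$, then
\begin{equation}\label{eq:bilinear}
\big|F_B(z+z')-F_B(z)-F_B(z')+F_B(0)\big|\le L\kappa_B\tau\tau'.
\end{equation}
\end{lemma}

\begin{proof}
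Let $\chi$ be a smooth even function on $\R^n$ that equals one for $|k|\le1/2$ and vanishes for $|k|\ge1$. Let $f_{\le U}$ have Fourier coefficients $\chi(k/U)\hat f(k)$. It is the convolution of $f$ with a Schwartz kernel at scale $1/U$ that has integral one and vanishing higher moments. Taylor's formula therefore gives $\|f-f_{\le U}\|_\infty\le LU^{-r}$. Note that $f_{\le1}=0$. The function $f_U:=f_{\le U}-f_{\le U/2}$ has spectrum in $\{U/4\le|k|\le U\}$ and satisfies $\|f_U\|_\infty\le LU^{-r}$.

Let $\psi$ be a smooth even function supported in $\{1/4\le|u|\le1\}$ with $\sum_{V\in2^\Z}\psi(u/V)=1$ for $u\ne0$. Let $g$ be the real Schwartz function with $\int g(s)e^{2\pi isu}\,ds=\psi(u)/(2\pi iu)$. We define
\[
F_B(x):=\frac1V\int_\R f_U\Big(x+\frac{s\omega}V\Big)g(s)\,ds=\sum_{k\in B}\frac{\psi(\theta(k)/V)}{2\pi i\,\theta(k)}\,\hat f_U(k)\,e^{2\pi ik\cdot x}.
\]
Then $\|F_B\|_\infty\le LU^{-r}/V$ and $\sum_B\omega\cdot\nabla F_B=f_{\le K}$. This proves \eqref{eq:decomp} with $\eta:=\|f-f_{\le K}\|_\infty$.

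Bernstein's inequality \cite[Chapter 11]{Boas} states that an exponential sum on $\R$ with frequencies in $[-w,w]$ has derivative bounded by $2\pi w$ times its supremum. Applying it along lines in the directions $z$ and $z'$, we obtain
\[
\|(z\cdot\nabla)(z'\cdot\nabla)F_B\|_\infty\le4\pi^2\tau\tau'V^2\|F_B\|_\infty\le L\kappa_B\tau\tau'.
\]
Integration over the parallelogram spanned by $z$ and $z'$ yields \eqref{eq:bilinear}.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

Theorem~\ref{thm:rec} is proved in Section~\ref{sec:recproof}, Theorem~\ref{thm:ex} in Section~\ref{sec:exproof}, and Corollary~\ref{cor:cyl} in Section~\ref{sec:cylproof}.

\subsection{Recurrence above the critical exponent}\label{sec:recproof}

We prove a slightly stronger one-sided statement, in which the times are integers and are near-returns of the rotation.

\begin{theorem}\label{thm:onesided}
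Let $d\ge2$ and $r>r_d$, and let $f\in C^r(\T^n)$ have mean zero. For every $\delta\in(0,1/2)$, there is an integer $t\ge1$ with $\|t\alpha\|\le3\delta$ and $I(t)<1$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:rec}]
After rescaling time, reflecting a coordinate if necessary, and translating $f$, we may assume that $\omega=(1,\alpha)$ and $x=0$. We claim that, along the integers,
\begin{equation}\label{eq:signs}
\liminf_{N\to\infty}I(N)\le0\le\limsup_{N\to\infty}I(N).
\end{equation}
For $d=1$, this is classical: $I(N)$ is an ergodic sum of a $C^1$ function with mean zero over a circle rotation, and such sums tend to zero along the denominators of the convergents of $\alpha$ \cite{Herman,Sidorov}. For $d\ge2$, apply Theorem~\ref{thm:onesided} to $\pm f/\delta$ and let $\delta\downarrow0$. The resulting times tend to infinity, because $\|t\alpha\|>0$ for each integer $t\ge1$. This proves \eqref{eq:signs}.

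If $\liminf_{t\to\infty}|I(t)|$ were positive, the continuous function $I$ would eventually have a fixed sign and be bounded away from zero, contrary to \eqref{eq:signs}.
\end{proof}

For the rest of this subsection, let $d,r,f,\delta$ be as in Theorem~\ref{thm:onesided}, and let $K$ be a large power of two. We first sort the blocks into groups $\cG_1,\dots,\cG_J$. Let $\kappa_j$ be the largest curvature of a block not in $\cG_1\cup\dots\cup\cG_{j-1}$, and let $\cG_j$ consist of all such blocks with $\kappa_B>\kappa_je^{-\sqrt{\log K}}$. Since the numbers $\log\kappa_B$ lie in $n$ intervals of length $L\log K$, we have
\begin{equation}\label{eq:J}
J\le L\sqrt{\log K}.
\end{equation}
We also put $\sigma:=\exp(-(\log K)^{3/4})$.

Next, we define times $T_j$, levels $\rho_j$, and symmetric convex bodies $D_j\subset\R^d$. Up to time $T_j$, the blocks in $\cG_j$ are almost additive simply because their curvature is small. After that time, we keep their phases small by shrinking $D_{j-1}$ to $D_j$. Start with
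\[
T_0:=0,\qquad\rho_0:=1,\qquad D_0:=[-\delta,\delta]^d.
\]
Given $\rho_{j-1}$ and $D_{j-1}\subseteq D_0$, let
\[
N_{j-1}(T):=\#\big(\Gamma\cap([-T,T]\times D_{j-1})\big).
\]
As $\delta<1/2$, the points counted here have distinct time coordinates, so $N_{j-1}(T)\le2T+1$. For $1\le j\le J$, we set
\begin{align*}
T_j&:=\inf\big\{T>0:\ \kappa_jT^2\ge\sigma\max\{\rho_{j-1},N_{j-1}(T)\}\big\},\\
\rho_j&:=\max\{\rho_{j-1},N_{j-1}(T_j)\},\\
D_j&:=\big\{\xi\in D_{j-1}:\ |\bar k\cdot\xi|\le T_j|\theta(k)|\text{ for all }B\in\cG_j\text{ and }k\in B\big\}.
\end{align*}
The function $N_{j-1}$ is nondecreasing and right-continuous. Therefore
\begin{equation}\label{eq:balance}
\kappa_jT_j^2=\sigma\rho_j,\qquad1\le j\le J.
\end{equation}
Since $\rho_j$ is nondecreasing and $\kappa_j$ is decreasing, it follows that $0<T_1\le\dots\le T_J$.

\begin{lemma}\label{lem:density}
We have $|D_J|\ge\exp(-L(\log K)^{3/4})$.
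\end{lemma}

\begin{proof}
We use the setting of Section~\ref{sec:greedy}. The set $\cC_0$ consists of the $d$ constraints defining $D_0$. For these, $v_c$ is a coordinate vector, $\eps_c=\delta$, $\lambda_c=\log(1/\delta)$, and $h_c=0$. The other elements of $\cC$ are the pairs $c=(j,k)$ such that $k\in B$ for some $B\in\cG_j$. For these, we put
\[
v_c:=\bar k,\qquad\eps_c:=T_j|\theta(k)|,\qquad h_c:=\log|k|,\qquad\lambda_c:=h_c-\log\eps_c.
\]
We order $\cC$ so that $\cC_0$ comes first and $j$ is nondecreasing afterwards. Then $D(\cC)=D_J$.

To verify \eqref{eq:system}, let $c=(j,k)\in G(\cA)$, where $\cA$ contains all elements smaller than $c$. Then $D(\cA)\subseteq D_{j-1}$. Consider the body $\cE:=[-T_j,T_j]\times D(\cA)$. If $e=(i,k')\in G(\cA)$ and $e\ge c$, then $T_i\ge T_j$, and so
\[
|\ell_{k'}|\le T_j|\theta(k')|+\eps_e\le2\eps_e\qquad\text{on }\cE.
\]
These vectors $k'$ are linearly independent, because the vectors $\bar k'$ are. Lemmas~\ref{lem:count}(ii) and~\ref{lem:volume} give
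\[
\rho_j\ge\#(\cE\cap\Gamma)\ge\frac{T_j|D(\cA)|}{L\prod_{e\in G(\cA),\,e\ge c}\eps_e}\ge\frac{T_j}L\exp\Big(-\sum_{e\in G(\cA),\ e<c}\lambda_e-\sum_{e\in G(\cA),\ e\ge c}h_e\Big).
\]
On the other hand, by \eqref{eq:balance}, the definition of $\cG_j$, and \eqref{eq:curv},
\[
\sigma\rho_j=\kappa_jT_j^2\le4e^{\sqrt{\log K}}\,|k|^{-r}\eps_cT_j=4e^{\sqrt{\log K}}\,T_j\exp\big(-\lambda_c-(r-1)h_c\big).
\]
Together, the two estimates give \eqref{eq:system} with $E=L(\log K)^{3/4}$, and we may assume that $E\ge\log(1/\delta)$. The lemma now follows from Theorem~\ref{thm:greedy} and Lemma~\ref{lem:volume}.
\end{proof}

We add one last stage. Let $T_{J+1}\ge T_J$ be arbitrary, and put $\kappa_{J+1}:=0$ and $\rho_{J+1}:=\max\{\rho_J,N_J(T_{J+1})\}$. By \eqref{eq:balance} and Lemma~\ref{lem:count}(ii) with $m=0$,
\begin{equation}\label{eq:two}
\kappa_jT_j^2\le\sigma\rho_j\quad\text{and}\quad\rho_j\ge2^{-d}|D_J|\,T_j,\qquad1\le j\le J+1.
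\end{equation}

Call an integer $t$ \emph{$m$-admissible} if $\|t\alpha\|\le m\delta$ and if, for all $1\le i\le J$ and $B\in\cG_i$, there is $z\in t\omega+\Z^n$ with
\[
|k\cdot z|\le mT_i|\theta(k)|\qquad\text{for all }k\in B.
\]
The difference of an $m$-admissible and an $m'$-admissible integer is $(m+m')$-admissible. Moreover, for $1\le j\le J+1$, the time coordinate of any point $(t,\xi)\in\Gamma\cap([-T_j,T_j]\times D_{j-1})$ is $1$-admissible. Indeed, one can take $z=(0,\xi)$ for $i<j$ and $z=t\omega$ for $i\ge j$.

\begin{lemma}\label{lem:defect}
Let $\Delta(s,t):=I(s+t)-I(s)-I(t)$. If $s,t\ge0$ are $3$-admissible and $1\le j\le J+1$, then
\[
|\Delta(s,t)|\le L(\sigma\rho_{j-1}+\kappa_jst)\log^2K+2\eta t.
\]
\end{lemma}

\begin{proof}
We use \eqref{eq:decomp}. The remainder $R$ contributes at most $2\eta t$. For $B\in\cG_i$ with $i<j$, we apply \eqref{eq:bilinear} to the points $z,z'$ provided by admissibility. By periodicity of $F_B$, the contribution of $B$ is then at most $L\kappa_iT_i^2=L\sigma\rho_i\le L\sigma\rho_{j-1}$. For $i\ge j$, we take $z=s\omega$ and $z'=t\omega$ instead and obtain the bound $L\kappa_jst$. Finally, there are at most $L\log^2K$ blocks.
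\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:onesided}]
Suppose that the assertion fails. Then
\begin{equation}\label{eq:positive}
I(t)\ge1\qquad\text{for every $3$-admissible }t\ge1.
\end{equation}
Let $A:=2\cdot4^{n+1}$. We claim that, if $K$ is large enough, then for each $0\le j\le J+1$ there is a $1$-admissible integer $t_j\in[0,T_j]$ with
\begin{equation}\label{eq:claim}
I(t_j)+1\ge A^{-j}\rho_j.
\end{equation}
For $j=0$, take $t_0=0$. Let $j\ge1$, and assume that $t_{j-1}$ has been found. Put $y:=\rho_j/(4^{n+1}\rho_{j-1})$. If $y\le1$, we can take $t_j:=t_{j-1}$.

Suppose that $y>1$. Then $\rho_j=N_{j-1}(T_j)$. Let $Z$ be the set of time coordinates of the points of $\Gamma\cap([0,T_j]\times D_{j-1})$. By symmetry, $\#Z\ge\rho_j/2$. A closed interval of length $T_{j-1}$ contains at most $4^n\rho_{j-1}$ elements of $Z$. This is trivial for $j=1$. For $j\ge2$, it follows from Lemma~\ref{lem:count}(i), since differences of the corresponding lattice points lie in $2([-T_{j-1},T_{j-1}]\times D_{j-2})$.

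Let $s_0:=0$, and let $s_i$ be the smallest element of $Z$ exceeding $s_{i-1}+T_{j-1}$, as long as there is one. The intervals $[s_i,s_i+T_{j-1}]$ cover $Z$, so at least $2y$ points are selected. Since $2y-1>y$, the points $s_0,\dots,s_m$ exist for $m:=\lceil y\rceil$.

The gaps $u_i:=s_i-s_{i-1}$ are $2$-admissible and exceed $t_{j-1}$. Hence \eqref{eq:positive} applies to $u_i-t_{j-1}$. By the induction hypothesis and Lemma~\ref{lem:defect},
\begin{align*}
I(s_i)-I(s_{i-1})&=I(t_{j-1})+I(u_i-t_{j-1})+\Delta(t_{j-1},u_i-t_{j-1})+\Delta(s_{i-1},u_i)\\
&\ge A^{-(j-1)}\rho_{j-1}-L(\sigma\rho_{j-1}+\kappa_jT_ju_i)\log^2K-4\eta u_i.
\end{align*}
We sum over $1\le i\le m$ and use $y\le m\le2y$, $\sum_iu_i\le T_j$, and \eqref{eq:two}. This gives
\[
I(s_m)\ge\rho_j\Big(2A^{-j}-L\sigma\log^2K-\frac{L\eta}{|D_J|}\Big).
\]
By \eqref{eq:J}, we have $A^{-j}\ge\exp(-L\sqrt{\log K})$. In view of the choice of $\sigma$, Lemma~\ref{lem:density}, and the bound $\eta\le LK^{-r}$, the two error terms add up to at most $A^{-j}$ when $K$ is large. How large $K$ must be depends neither on $j$ nor on $T_{J+1}$. So \eqref{eq:claim} holds with $t_j:=s_m$, and the claim is proved.

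Now take $j=J+1$. By \eqref{eq:decomp}, \eqref{eq:claim}, and \eqref{eq:two},
\[
1+2\sum_B\|F_B\|_\infty+\eta T_{J+1}\ge I(t_{J+1})+1\ge A^{-J-1}2^{-d}|D_J|\,T_{J+1}.
\]
Letting $T_{J+1}\to\infty$ with $K$ fixed, we arrive at
\[
LK^{-r}\ge\eta\ge A^{-J-1}2^{-d}|D_J|\ge\exp\big(-L(\log K)^{3/4}\big).
\]
This is false for large $K$.
\end{proof}

\subsection{Non-recurrent integrals}\label{sec:exproof}

\begin{proof}[Proof of Theorem~\ref{thm:ex}]
We first choose $1<\gamma_0<\gamma<2$. If $r<r_d$, take $\gamma$ with $P_d(\gamma)>r$, and let $\gamma_0\in(1,\gamma)$ be arbitrary. If $d\ge4$ and $r=r_d$, let $\gamma$ be a maximizer of $P_d$, and take $\gamma_0$ so close to one that $P_d(\gamma_0)<r$. This is possible by Remark~\ref{rem:values}. In both cases,
\begin{equation}\label{eq:margin}
Q_j:=(P_d(\gamma)-r)\gamma^j+(r-P_d(\gamma_0))\gamma_0^j\qquad\text{satisfies}\qquad Q_j/j\to\infty.
\end{equation}
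The sequence $X_j:=\gamma^j-\gamma_0^j$, $j\ge0$, is nonnegative and increasing. Put $a_j:=\lceil\exp(X_{j+d+1}-X_{j+1})\rceil$. Let $k_0,\dots,k_d$ be the standard basis of $\Z^n$, and define
\[
k_{j+d+1}:=k_j-a_jk_{j+1},\qquad j\ge0.
\]
Any $d+1$ consecutive vectors of this sequence form a basis of $\Z^n$. By induction,
\begin{equation}\label{eq:size}
|k_j|\le3^je^{X_j},
\end{equation}
because the bounds for $k_j$ and $k_{j+1}$ imply $|k_{j+d+1}|\le7\cdot3^je^{X_{j+d+1}}$.

Next, we construct $\omega$. For a large integer $N$, set $\vartheta_N=\dots=\vartheta_{N+d}=1$ and solve
\begin{equation}\label{eq:backward}
\vartheta_j=a_j\vartheta_{j+1}+\vartheta_{j+d+1}
\end{equation}
backwards for $0\le j<N$. The solution is positive and nonincreasing, so $a_j\le\vartheta_j/\vartheta_{j+1}\le a_j+1$ for $j<N$. We divide by $\vartheta_0$ and pass to a subsequential limit as $N\to\infty$. The result is a positive solution of \eqref{eq:backward} for all $j\ge0$, with $\vartheta_0=1$ and the same bounds on the ratios. Consequently,
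\begin{equation}\label{eq:small}
-\log\vartheta_j=X_{j+1}+\dots+X_{j+d}+O(j)\qquad\text{as }j\to\infty.
\end{equation}
With $\omega:=(1,\vartheta_1,\dots,\vartheta_d)$, we have $k_j\cdot\omega=\vartheta_j$ for all $j$.

To see that $\omega$ is non-resonant, let $k\in\Z^n$ satisfy $k\cdot\omega=0$. Consider the matrix with rows $k,k_{j+1},\dots,k_{j+d}$. Replacing its first column by its product with $\omega$ does not change the determinant, and the new column has entries $0,\vartheta_{j+1},\dots,\vartheta_{j+d}$. Expanding along this column and using \eqref{eq:size} and \eqref{eq:small}, we get
\[
|\det(k,k_{j+1},\dots,k_{j+d})|\le d\,|k|\,\vartheta_{j+1}\prod_{i=2}^d3^{j+i}e^{X_{j+i}}\le|k|\exp\big(-X_{j+d+1}+O(j)\big).
\]
The determinant is an integer, so it vanishes for large $j$. Thus, for $m=d$, we have $k\in\spn(k_{j+1},\dots,k_{j+m})$ for all large $j$. If this holds for some $1\le m\le d$, then it holds for $m-1$, as one sees by intersecting two consecutive spans and using the independence of $k_{j+1},\dots,k_{j+m+1}$. Hence $k=0$.

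Finally, let
\[
f(x):=\sum_{j\ge0}b_j\sin(2\pi k_j\cdot x),\qquad b_j:=2^{-j}\big(3^je^{X_j}\big)^{-r}.
\]
By \eqref{eq:size}, $\sum_jb_j|k_j|^r<\infty$. So the series converges in $C^r$, and $f$ has mean zero. The integral $I(t,0)$ is given by \eqref{eq:poincare}, where all terms on the right are nonnegative. For $1/(2\vartheta_{j-1})\le|t|\le1/(2\vartheta_j)$, we have $|\sin(\pi\vartheta_jt)|\ge2\vartheta_j|t|$, and therefore
\[
I(t,0)\ge\frac{4b_j\vartheta_jt^2}{\pi}\ge\frac{b_j\vartheta_j}{\pi\vartheta_{j-1}^2}.
\]
By \eqref{eq:small}, the logarithm of the right-hand side equals
\[
-rX_j+2(X_j+\dots+X_{j+d-1})-(X_{j+1}+\dots+X_{j+d})+O(j)=Q_j+O(j).
\]
This tends to infinity by \eqref{eq:margin}. Since these ranges of $|t|$ cover a half-line, the proof is complete.
\end{proof}

\subsection{Cylindrical transformations}\label{sec:cylproof}

\begin{proof}[Proof of Corollary~\ref{cor:cyl}]
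(i) Fix $y\in\T^d$, and let $g$ be a smooth function with compact support in $(0,1)$ and integral one. Define $f(s,z):=g(s)\varphi(y+z-s\alpha)$ for $s\in[0,1)$ and $z\in\T^d$. Then $f\in C^r(\T^{d+1})$ has mean zero. For $\omega=(1,\alpha)$ and all integers $N\ge0$, we have $I(N,0)=S_N(y)$. The first assertion is therefore \eqref{eq:signs}. The increments of $S_N(y)$ are bounded, so $|S_N(y)|\to\infty$ would force $S_N(y)\to+\infty$ or $S_N(y)\to-\infty$. Hence no orbit is discrete.

(ii) Let $f$ and $\omega=(1,\alpha)$ be as in Theorem~\ref{thm:ex}, and put $\varphi(y):=\int_0^1f(s,y+s\alpha)\,ds$. This function is of class $C^r$ and has mean zero. Moreover, $S_N(0)=I(N,0)\to\infty$ as $|N|\to\infty$, so there is a discrete orbit. By the theorem of Gottschalk and Hedlund \cite[Chapter 14]{GH} (see also \cite{FL}), the cylindrical transformation of a continuous function with mean zero over a minimal rotation of a torus is topologically transitive unless the function is a continuous coboundary. The latter is impossible here, because the sums $S_N(0)$ are unbounded.
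\end{proof}

\end{document}
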